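\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=red,citecolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\grad}{grad}
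\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Lefschetz theorems for Gaussian analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lefschetz hyperplane theorem controls the topology of ample divisors in projective manifolds. It fails for zero sets of holomorphic functions on open manifolds, which need not even be connected.

We prove that it holds almost surely for the invariant Gaussian analytic functions on $\C^n$ and on the unit ball, at every intensity. The common zero set of $r<n$ independent such functions is connected, has one end, and is homotopy equivalent to an infinite wedge of spheres of dimension $n-r$. The method has two further consequences. The gradient flow divides the hyperbolic plane into bounded cells of equal area, one for each random zero. Random divisors of large degree in a projective manifold have intrinsic diameter of order one.
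\end{abstract}

\maketitle

\begingroup
\hypersetup{linkcolor=black}
\setcounter{tocdepth}{1}
\tableofcontents
\endgroup

\section{Introduction}

The Lefschetz hyperplane theorem asserts that if $Z$ is a smooth intersection of $r$ ample divisors in a projective manifold $X$ of dimension $n$, then the pair $(X,Z)$ is $(n-r)$-connected. In particular, $Z$ is connected when $r<n$. Compactness is essential: the function $\sin z_1$ on $\C^n$ grows slowly, and its zero set has infinitely many components. This paper deals with the problem of whether the theorem holds on open manifolds for \emph{random} equations.

There are two standard models. Let $M$ be $\C^n$ or the unit ball $\Ball^n$. Set $\varphi:=\frac12|z|^2$ in the first case and $\varphi:={-}\frac12\log(1-|z|^2)$ in the second, so that $\omega:=dd^c\varphi$ is the flat, respectively the complex hyperbolic, metric. The \emph{Gaussian analytic function of intensity $L>0$} is
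$$ f(z)=\sum_{\alpha\in\N^n}\xi_\alpha\sqrt{c_\alpha}\,z^\alpha,\qquad c_\alpha:=\frac{L^{|\alpha|}}{\alpha!}\ \text{ on }\C^n,\qquad c_\alpha:=\frac{\Gamma(L+|\alpha|)}{\Gamma(L)\,\alpha!}\ \text{ on }\Ball^n, $$
where the $\xi_\alpha$ are independent standard complex Gaussians. The law of its zero set is invariant under all holomorphic isometries of $M$, and the mean of the corresponding current of integration is $L\omega$, see \cite{HKPV09,BMP15}.

The closest earlier result on the topology of these zero sets is due to Gayet \cite{Gay24}. He showed that for the common zero set of $r$ independent functions on $\C^n$, intersected with a large domain, only the mean Betti number of degree $n-r$ grows as fast as the volume of the domain. This is a Lefschetz theorem at the level of densities. It does not bound the number of components, since these are all unbounded and have density zero in any case. As far as we know, connectedness has remained open even for one function on $\C^2$.

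On the ball it is less clear what to expect. As $L\to0$, the zero set becomes arbitrarily sparse. Independent percolation on hyperbolic graphs has a phase with infinitely many infinite clusters \cite{Hut19}, and some statistics of the zeros in the disc do undergo a transition in $L$, see \cite{BNPS18}. We show that the topology has no such transition.

\subsection*{Zero sets in the flat and hyperbolic models}

Our main result determines the homotopy type of the zero set in both models.

\begin{thmA}\label{thm:main1}
Let $M$ be $\C^n$ or $\Ball^n$, let $L>0$ and let $1\leq r<n$. Let $Z\subseteq M$ be the common zero set of $r$ independent Gaussian analytic functions of intensity $L$. Then almost surely:
\begin{enumerate}[\normalfont (a)]
\item $Z$ is a connected complex manifold of dimension $n-r$ with exactly one end,
\item $Z$ is homotopy equivalent to a wedge of countably infinitely many spheres of dimension $n-r$, and
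\item if $r=1$, then $\pi_1(M\setminus Z)\simeq\Z$.
\end{enumerate}
\end{thmA}

When $r=n-1$, the classification of open surfaces \cite{Ric63} gives more: $Z$ is almost surely homeomorphic to the orientable surface of infinite genus with one end.

The proof uses the downward gradient flow of $|f|^2e^{-2L\varphi}$. For $M=\C$, Sodin and Tsirelson \cite{ST06} proposed to divide the plane into the basins of attraction of the zeros under this flow. Nazarov, Sodin and Volberg \cite{NSV07} proved that the basins are bounded and have equal areas. We obtain the corresponding statement in both models and in every dimension.

\begin{corA}\label{cor:main1}
Let $M$ be $\C^n$ or $\Ball^n$, where $n\geq1$, and let $Z$ be the zero set of a Gaussian analytic function of intensity $L>0$. Then the following holds almost surely. The gradient trajectory of almost every $x\in M$ converges to a point $\rho(x)\in Z$, preimages of compact sets under $\rho$ are relatively compact in $M$, and
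$$\rho_*(L\omega^n)=\omega^{n-1}|_Z.$$
In particular, in the hyperbolic plane every zero has a relatively compact basin, of area $1/L$ with respect to $\omega$.
\end{corA}

Both results are derived from the study, in Sections \ref{sec:curves} and \ref{sec:lefschetz}, of Gaussian sections of positive vector bundles on K\"ahler manifolds of bounded geometry. The general Lefschetz theorem is Theorem \ref{thm:lefschetz}. It applies also on arbitrary coverings of projective manifolds.

\subsection*{Random subvarieties of projective manifolds}

Our estimates are uniform in the geometry, and so they give new information in the compact case as well. Let $X$ be a projective manifold of dimension $n$ and let $\sL$ be a hermitian line bundle on $X$ whose curvature form $\omega$ is positive. We measure lengths with $\omega$, and we equip $H^0(X,\sL^{\otimes k})$ with the Gaussian measure defined by the $L^2$ inner product.

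\begin{thmA}\label{thm:main2}
Let $1\leq r<n$ and let $Z_k\subseteq X$ be the common zero set of $r$ independent random sections of $\sL^{\otimes k}$. Then for every $p>0$ there exists $C_p>0$ such that the following holds for all large $k$.
\begin{enumerate}[\normalfont (a)]
\item With probability at least $1-k^{-p}$, every continuous map of a disc $(D^j,\partial D^j)\to(X,Z_k)$ with $j\leq n-r$ can be deformed into $Z_k$ by a homotopy which fixes $\partial D^j$ and moves each point by at most
$$\frac{C_p\log k}{\sqrt k\,\log\log k}.$$
\item If $r=1$, then the diameter of $Z_k$ in its induced Riemannian metric satisfies $\Exp\big[(\diam Z_k)^p\big]\leq C_p$.
\end{enumerate}
\end{thmA}

Part (a) says that the Lefschetz theorem holds locally, almost down to the natural scale $k^{-1/2}$. Part (b) has no deterministic counterpart, since the diameters of plane curves are unbounded by \cite{Bog94}. The known deterministic upper bounds are polynomial in $k$, see \cite{FS99,AG23}. The order of magnitude in (b) is optimal, because $Z_k$ cannot lie in a coordinate ball.

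Let us describe the proofs. The topological part is Bott's argument \cite{Bot59}, in the form given by Griffiths \cite{Gri69}: away from the zero set, the norm of a section has only critical points of large index. On an open manifold this is not enough, as gradient curves may escape to infinity. We rule this out in Theorem \ref{thm:curves}. The underlying idea is that of \cite{NSV07}, which was also used in \cite{CPPR10}: a long gradient curve forces the gradient to be small along most of its length, and this is improbable.

The new difficulty is that in the ball the volume grows exponentially, whereas for small $L$ the correlations decay at a much slower exponential rate. A curve may therefore visit very many points whose jets are far from independent. We deal with this by working on two logarithmic scales. We follow the curve in steps of the larger scale, which makes different steps almost independent. At each step we test the curve on concentric shells of the smaller scale, and the gain from these shells outweighs the number of possible steps.

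\section{Preliminaries}

Throughout, $M$ is a connected K\"ahler manifold of dimension $n$, and $E$ is a hermitian holomorphic vector bundle on $M$ of rank $r$, where $1\leq r\leq n$. We denote Chern connections by $\nabla$ and open geodesic balls by $B(x,t)$. A \emph{net} is a maximal subset of $M$ whose points have mutual distances at least $1$. The unit balls around the points of a net cover $M$. The operator $d^c$ is normalised by $dd^c\log|z|=\delta_0$ on $\C$.

\subsection{Bounded geometry}

\begin{definition}\label{dfn:bounded}
Let $A\geq1$. The pair $(M,E)$ has \emph{$A$-bounded geometry} if each point of $M$ is the centre of a holomorphic chart onto $\Ball^n$, over which $E$ has a holomorphic frame, such that the matrices of the metrics on $M$ and on $E$, as well as their inverses, have $C^2$-norm at most $A$.
\end{definition}

The letters $c$ and $C$ denote positive constants which depend only on $n$, $r$ and $A$, and which may change from line to line. If $(M,E)$ has $A$-bounded geometry, then $M$ is complete, and for every net $\Lambda$ we have
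\begin{equation}\label{eq:growth}
\vol B(x,1)\geq c\quad\text{and}\quad \vol B(x,t)+\#\big(\Lambda\cap B(x,t)\big)\leq Ce^{Ct}.
\end{equation}
By the Cauchy estimates, every holomorphic section $\sigma$ of $E$ satisfies
\begin{equation}\label{eq:cauchy}
|\sigma(x)|^2+|\nabla\sigma(x)|^2+|\nabla\nabla\sigma(x)|^2\leq C\int_{B(x,1)}|\sigma|^2.
\end{equation}

Let $P(E)$ be the bundle of lines in $E$. Its real dimension is
$$\beta:=2(n+r-1).$$
The Chern connection and the Fubini--Study metrics on the fibres define a Riemannian metric on $P(E)$. The projection to $M$ is a Riemannian submersion whose fibres have constant volume, and each ball of radius $\delta\leq1$ in $P(E)$ has volume at least $c\delta^\beta$.

\subsection{Gaussian sections}

Let $(\sigma_i)$ be a finite or countable family of holomorphic sections of $E$ such that $\sum|\sigma_i|^2$ converges locally uniformly, and let $\xi_i$ be independent standard complex Gaussians. The series $s:=\sum\xi_i\sigma_i$ almost surely converges locally uniformly, see \cite[Chapter 2]{HKPV09}. We call $s$ a \emph{Gaussian section}. Its covariance kernel and its $1$-jet are
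$$K(x,y):=\sum\sigma_i(x)\otimes\sigma_i(y)^*\quad\text{and}\quad J(x):=\big(s(x),\nabla s(x)\big).$$
Thus $J$ is a random section of $E\oplus(\Omega^1_M\otimes E)$.

\begin{definition}\label{dfn:admissible}
A Gaussian section $s$ is \emph{$A$-admissible} if $(M,E)$ has $A$-bounded geometry and if for all $x,y\in M$:
\begin{enumerate}[\normalfont (a)]
\item $\|K(x,y)\|\leq Ae^{-\dist(x,y)/A}$, and
\item all eigenvalues of the covariance operator of $J(x)$ are at least $1/A$.
\end{enumerate}
It is \emph{admissible} if it is $A$-admissible for some $A$.
\end{definition}

No relation is imposed between the rate of decay in (a) and the rate of growth in \eqref{eq:growth}. Applying \eqref{eq:cauchy} to $K$ in each of its two variables, we obtain
\begin{equation}\label{eq:jets}
\big\|\Exp\big[J(x)\otimes J(y)^*\big]\big\|\leq Ce^{-\dist(x,y)/A}.
\end{equation}

Recall that $E$ is \emph{Griffiths positive} if its curvature $\Theta$ satisfies $\langle\Theta(v,\overline v)u,u\rangle>0$ for all nonzero $v\in T_{M,x}$ and $u\in E_x$. If we take $r$ independent copies of an admissible section of a positive line bundle, then we get an admissible section of a Griffiths positive bundle of rank $r$. We will apply this to the following two examples.

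\begin{example}\label{exa:models}
Let $M$ be $\C^n$ or $\Ball^n$. We view the Gaussian analytic function $f$ of intensity $L$ as a section $s$ of the trivial line bundle with the metric $|s|:=|f|e^{-L\varphi}$, which has positive curvature. The covariance of $f$ is $e^{L\langle z,w\rangle}$, respectively $(1-\langle z,w\rangle)^{-L}$. Holomorphic isometries act transitively on $M$, and they lift to isometries of the line bundle which preserve the law of $s$. Hence it is enough to check Definition \ref{dfn:admissible} for $x=0$. There we have $\|K(0,y)\|=e^{-L\varphi(y)}$, which decays at least exponentially in $\dist(0,y)$. Moreover, the value and the first derivatives of $f$ at $0$ are independent, with variances $1$ and $L$. Thus $s$ is admissible for every $L>0$.
\end{example}

\begin{example}\label{exa:projective}
Let $(X,\sL,\omega)$ be as in the introduction, and let $M$ be a connected covering of $X$, possibly $X$ itself. Equip $M$ with the metric $k\omega$, let $E$ be the pullback of $\sL^{\otimes k}$, and let $(\sigma_i)$ be an orthonormal basis of the space of holomorphic $L^2$ sections of $E$. Then for all large $k$ the section $s$ is $A$-admissible, with $A$ independent of $k$. Indeed, the charts in Definition \ref{dfn:bounded} are obtained by rescaling by $\sqrt k$. Condition (a) is the estimate of \cite{MM15}: in the unscaled metric, the Bergman kernel is bounded by a constant times $k^n\exp\big({-}\lambda\sqrt k\dist_\omega(x,y)\big)$ for some $\lambda>0$. Condition (b) says that each $1$-jet of norm one is the jet of a section whose $L^2$ norm is uniformly bounded. Such sections are the peak sections given by H\"ormander's estimate, as in \cite{Tia90}.
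\end{example}

\subsection{Critical points}

We include the proofs of two standard facts on the function $|s|^2$.

\begin{lemma}\label{lem:morse}
Let $s$ be an admissible Gaussian section with zero set $Z$. Then almost surely $s$ is transverse to the zero section, and all critical points of $|s|^2$ on $M\setminus Z$ are nondegenerate.
\end{lemma}

\begin{proof}
In the total space of $E\oplus(\Omega_M^1\otimes E)$ consider the submanifolds
$$\Sigma_0:=\{(u,T)\mid u=0\}\quad\text{and}\quad\Sigma_1:=\{(u,T)\mid u\neq0,\ \langle T,u\rangle=0\}.$$
The map $(u,T)\mapsto\langle T,u\rangle\in\Omega^1_M$ is a submersion where $u\neq0$, and its composition with $J$ is $\partial|s|^2$. Hence we have to show that $J$ is almost surely transverse to $\Sigma_0$ and $\Sigma_1$.

By Definition \ref{dfn:admissible}(b), each point has a neighbourhood $W$ over which the jets of finitely many sections $\sigma_1,\dots,\sigma_l$ generate the jet bundle. Fix the coefficients $\xi_i$ for $i>l$. Then $(\xi_1,\dots,\xi_l,x)\mapsto J(x)$ is a submersion on $\C^l\times W$. By the theorems of Sard and Fubini, transversality holds almost surely over $W$. Countably many such sets $W$ cover $M$.
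\end{proof}

The next lemma goes back to \cite{Bot59,Gri69}.

\begin{lemma}\label{lem:index}
Let $s$ be a holomorphic section of a Griffiths positive bundle $E$, and let $x$ be a critical point of $|s|^2$ with $s(x)\neq0$. Then the index of $x$ is at least $n-r+1$.
\end{lemma}

\begin{proof}
Since $\langle\nabla s,s\rangle=0$ at $x$, the map $\nabla s\colon T_{M,x}\to E_x$ has rank at most $r-1$. Hence its kernel $W$ has complex dimension $l\geq n-r+1$. For $0\neq v\in W$ we have
$$\partial\dbar|s|^2(v,\overline v)=|\nabla_vs|^2-\langle\Theta(v,\overline v)s,s\rangle<0.$$
Therefore the real Hessian $Q$ of $|s|^2$ satisfies $Q(v)+Q(iv)<0$ for such $v$. If $Q$ is nonnegative on a real subspace $V\subseteq W$, it follows that $V\cap iV=0$, and so $V$ has real dimension at most $l$. Thus $Q|_W$ has at least $l$ negative eigenvalues.
\end{proof}

\section{Long gradient curves}\label{sec:curves}

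A \emph{gradient curve} of a section $s$ is a maximal integral curve of the vector field $\grad|s|^2$. For $x\in M$ we set
$$R(x):=\sup\big\{\dist(x,y)\mid y\text{ lies on a gradient curve which meets }B(x,5)\big\}.$$
The condition $R(x)>t$ is open in $s$, so $R(x)$ is a random variable with values in $[0,\infty]$. The following estimate is the core of the paper. It needs no positivity of $E$.

\begin{theorem}\label{thm:curves}
Let $s$ be an $A$-admissible Gaussian section. Then for all $o\in M$ and $t\geq1$ we have
$$\Prob\big(R(o)>t\big)\leq Ce^{-ct\log t}.$$
\end{theorem}

We do not claim that the exponent is optimal. For $M=\C$, the tail of the diameter of a basin has exponent of order $t(\log t)^{3/2}$ by \cite{NSV07}.

\begin{proof}
We may assume that $t$ is large in terms of $n$, $r$ and $A$. Fix a net $\Lambda$, and set
$$\ell:=4A\log t,\qquad b:=\eta\log t,\qquad N:=\Big\lfloor\frac{t}{2\ell}\Big\rfloor,\qquad H:=(\log t)^2,\qquad\delta:=\frac{4H}{N}.$$
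Here $0<\eta\leq1/2$ is a constant, chosen by \eqref{eq:growth} so that
\begin{equation}\label{eq:smallballs}
\vol B(x,b+4)\leq Ct^{1/4}\quad\text{for all }x\in M.
\end{equation}
Note that $\delta\leq C(\log t)^3/t$.

\medskip

\emph{Step 1.}
We first discretise long curves. A \emph{chain} is a sequence $x_1,\dots,x_N$ in $\Lambda$ such that
$$\dist(o,x_1)\leq6,\qquad\dist(x_j,x_{j+1})\leq\ell+2,\qquad\dist(x_i,x_j)\geq\ell\ \text{ for }i\neq j.$$
By \eqref{eq:growth} there are at most $e^{Ct}$ pairs consisting of a chain and a subset of $\{1,\dots,N\}$.

Let $\gamma$ be a compact arc which starts in $B(o,5)$ and ends outside $B(o,t)$. We claim that there is a chain such that $\gamma$ meets every ball $B(x_j,1)$ and ends outside every closed ball $\overline B(x_j,\ell+1)$.

Indeed, choose $x_1\in\Lambda$ at distance less than $1$ from the initial point of $\gamma$. Given $x_j$, let $\tau_j$ be the last time at which $\gamma$ lies in $\overline B(x_j,\ell+1)$, and choose $x_{j+1}\in\Lambda$ at distance less than $1$ from $\gamma(\tau_j)$. For $j\leq N$ we have
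$$\overline B(x_j,\ell+1)\subseteq B\big(o,6+j(\ell+2)\big)\subseteq B(o,t),$$
so this ball does not contain the endpoint of $\gamma$. The times $\tau_j$ increase, and from time $\tau_j$ on the arc stays at distance at least $\ell+1$ from $x_j$. Hence $\dist(x_i,x_j)\geq\ell$ for $i>j$, which proves the claim.

\medskip

\emph{Step 2.}
In Steps 2--4 we fix a chain. For a constant $a\geq2$, to be chosen in a moment, set $\nu:=\lfloor b/a\rfloor$ and consider the shells
$$S_{j,i}:=\{y\in M\mid ai\leq\dist(y,x_j)\leq ai+1\}\quad\text{for }1\leq j\leq N,\ 1\leq i\leq\nu.$$
Let $Y$ be a set obtained by choosing either at most one point from each shell, or at most one point from each ball $B(x_j,b+4)$. We claim that
\begin{equation}\label{eq:spectrum}
\text{the covariance operator of }\big(J(y)\big)_{y\in Y}\text{ has spectrum in }\Big[\frac1{2A},C\Big].
\end{equation}

Points in $S_{j,i}$ and $S_{j,i'}$ are at distance at least $a|i-i'|-1$. Points which belong to different indices $j$ are at distance at least $\ell-2b-8\geq\ell/2$. Since $\#Y\leq t$, it follows from \eqref{eq:jets} that in each row of the covariance matrix the norms of the off-diagonal blocks add up to at most
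$$C\sum_{l\geq1}e^{-(al-1)/A}+Ct\,e^{-\ell/(2A)}.$$
The last term equals $C/t$. We fix $a$ so large that the whole expression is at most $1/(2A)$ for large $t$. By the Schur test, the off-diagonal part then has operator norm at most $1/(2A)$. The diagonal blocks have spectrum in $[1/A,C]$, and \eqref{eq:spectrum} follows.

\medskip

\emph{Step 3.}
Call an index $j$ \emph{tame} if $|s|\leq H$ on $B(x_j,b+3)$. We show that for each subset $I\subseteq\{1,\dots,N\}$ with $\#I\geq N/2$ we have
\begin{equation}\label{eq:wild}
\Prob(\text{no index in }I\text{ is tame})\leq e^{-ct(\log t)^3}.
\end{equation}

By the upper bound in \eqref{eq:spectrum} there is a constant $\lambda>0$ such that
$$\Exp\Big[\exp\Big(\lambda\sum_{j\in I}|s(y_j)|^2\Big)\Big]\leq2^{r\#I}\quad\text{for all }y_j\in B(x_j,b+4).$$
Set $G_j:=\int_{B(x_j,b+4)}e^{\lambda|s|^2}$. Integrating over the points $y_j$ and using \eqref{eq:smallballs}, we get
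$$\Exp\Big[\prod_{j\in I}G_j\Big]\leq(Ct^{1/4})^{\#I}.$$
If $j$ is not tame, then by \eqref{eq:cauchy} the mean of $|s|^2$ over some unit ball in $B(x_j,b+4)$ is at least $cH^2$. By Jensen's inequality this gives $G_j\geq ce^{cH^2}$. By Markov's inequality, the probability in \eqref{eq:wild} is thus at most $(Ct^{1/4}e^{-cH^2})^{\#I}$. Since $H^2N\geq ct(\log t)^3$, we obtain \eqref{eq:wild}.

\medskip

\emph{Step 4.}
For $w=(y,[u])\in P(E)$, where $u\in E_y$ is a unit vector, set
$$q(w):=\big|\langle\nabla s(y),u\rangle\big|+\big|s(y)-\langle s(y),u\rangle u\big|.$$
This function measures the size of the gradient of $|s|$, but unlike that gradient it is Lipschitz near the zeros of $s$. More precisely, if $s(y)\neq0$, then
\begin{equation}\label{eq:qgrad}
q\big(y,[s(y)]\big)\leq C\,\big|\grad|s|\big|(y).
\end{equation}
Moreover, if $j$ is tame, then \eqref{eq:cauchy} shows that $q$ is locally Lipschitz with constant $CH$ over $B(x_j,b+2)$.

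Call an index $j$ \emph{slow} if it is tame and if there exists a smooth arc $\gamma_j\subseteq\overline B(x_j,b+1)$ such that $s$ does not vanish on $\gamma_j$, the function $\dist(\cdot,x_j)$ takes all values in $[1,b+1]$ on $\gamma_j$, and
\begin{equation}\label{eq:slowarc}
\int_{\gamma_j}\big|\grad|s|\big|\leq\delta,
\end{equation}
where we integrate with respect to arc length. We show that for each subset $I\subseteq\{1,\dots,N\}$ with $\#I\geq N/4$,
\begin{equation}\label{eq:slow}
\Prob(\text{all indices in }I\text{ are slow})\leq e^{-ct\log t}.
\end{equation}
Here the left hand side may be read as an outer probability.

Let $j$ be slow and let $1\leq i\leq\nu$. By \eqref{eq:slowarc}, the part of $\gamma_j$ on which $\big|\grad|s|\big|>4\delta$ has length at most $1/4$. Its image under the $1$-Lipschitz function $\dist(\cdot,x_j)$ has measure at most $1/4$. Hence the image of the remaining part of $\gamma_j$ meets the interval $[ai+\frac14,ai+\frac34]$ in a set of measure at least $1/4$. This set contains at least $1/(16\delta)$ numbers whose mutual distances are at least $2\delta$. Choose corresponding points $y$ on the remaining part of $\gamma_j$, and consider the open balls of radius $\delta$ in $P(E)$ around the points $\big(y,[s(y)]\big)$. These balls are disjoint and lie over $S_{j,i}$. By \eqref{eq:qgrad} and the Lipschitz bound, there is a constant $C_1$ such that $q\leq C_1H\delta$ on each of them. Therefore, setting
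$$V_{j,i}:=\vol\big\{w\in P(E)|_{S_{j,i}}\mid q(w)\leq C_1H\delta\big\},$$
we have
\begin{equation}\label{eq:lower}
V_{j,i}\geq c\delta^{\beta-1}\quad\text{whenever }j\text{ is slow}.
\end{equation}

On the other hand, set $\kappa:=\nu\cdot\#I$, and fix points $w_{j,i}\in P(E)|_{S_{j,i}}$ for $j\in I$ and $1\leq i\leq\nu$. The two vectors which occur in the definition of $q(w)$ form an orthogonal projection of $J(y)$ onto a complex vector space of real dimension $\beta$. By the lower bound in \eqref{eq:spectrum}, the joint density of these projections at all the points $w_{j,i}$ is at most $C^\kappa$. Thus
$$\Prob\big(q(w_{j,i})\leq C_1H\delta\text{ for all }j,i\big)\leq\big(C(H\delta)^\beta\big)^\kappa.$$
Integrating over the points $w_{j,i}$ and using \eqref{eq:smallballs}, we get
\begin{equation}\label{eq:upper}
\Exp\Big[\prod_{j\in I}\prod_{i=1}^\nu V_{j,i}\Big]\leq\big(Ct^{1/4}(H\delta)^\beta\big)^\kappa.
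\end{equation}
By \eqref{eq:lower}, \eqref{eq:upper} and Markov's inequality, the probability in \eqref{eq:slow} is at most
$$\big(Ct^{1/4}H^\beta\delta\big)^\kappa\leq t^{-\kappa/2}.$$
Since $\kappa\geq\nu N/4\geq ct$, this proves \eqref{eq:slow}.

\medskip

\emph{Step 5.}
Assume now that $R(o)>t$. Then some arc $\gamma$ of a nonconstant gradient curve joins $B(o,5)$ to the complement of $B(o,t)$. Consider the chain given by Step 1. For each $j$ the arc $\gamma$ contains a subarc $\gamma_j\subseteq\overline B(x_j,b+1)$ on which $\dist(\cdot,x_j)$ takes all values in $[1,b+1]$. These subarcs are pairwise disjoint.

The function $|s|$ is positive and strictly monotone along $\gamma$, and its derivative with respect to arc length is $\pm\big|\grad|s|\big|$. For tame indices $j$, the ranges of $|s|$ on the arcs $\gamma_j$ are therefore disjoint subintervals of $[0,H]$, and
$$\sum_{j\text{ tame}}\int_{\gamma_j}\big|\grad|s|\big|\leq H.$$
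So \eqref{eq:slowarc} fails for at most $H/\delta=N/4$ tame indices. Consequently, either at least $N/2$ indices are not tame, or at least $N/4$ indices are slow. Summing \eqref{eq:wild} and \eqref{eq:slow} over all chains and all subsets $I$, we conclude that
$$\Prob\big(R(o)>t\big)\leq e^{Ct}\big(e^{-ct(\log t)^3}+e^{-ct\log t}\big),$$
which implies the theorem.
\end{proof}

\section{Lefschetz results}\label{sec:lefschetz}

This section contains the proofs of Theorem \ref{thm:main1} and Corollary \ref{cor:main1}. We call a holomorphic section $s$ \emph{regular} if it satisfies the conclusions of Lemma \ref{lem:morse}, and if for each compact set in $M$ the union of the gradient curves which meet it is relatively compact. By Lemma \ref{lem:morse}, and by Theorem \ref{thm:curves} applied to the points of a net, an admissible Gaussian section is almost surely regular.

\begin{proposition}\label{pro:flow}
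Let $s$ be a regular section of a Griffiths positive bundle $E$, and let $Z$ be its zero set. Let $\phi_\tau$ be the flow of ${-}\grad|s|^2$, and let $U$ be the set of all $x\in M$ such that $\phi_\tau(x)$ converges to a point $\rho(x)\in Z$ as $\tau\to\infty$.
\begin{enumerate}[\normalfont (a)]
\item The set $U$ is open, and the convergence is locally uniform on $U$. In particular, $\rho\colon U\to Z$ is a deformation retraction.
\item The set $M\setminus U$ is a countable union of immersed submanifolds of real codimension at least $n-r+1$.
\item If $j\leq n-r$, then every continuous map $(D^j,\partial D^j)\to(M,U)$ can be deformed into $U$ by an arbitrarily small homotopy which fixes $\partial D^j$.
\item If $r<n$, then $U\cap W$ is nonempty and connected for every nonempty connected open set $W\subseteq M$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow is complete, because all gradient curves are relatively compact. Let $z\in Z$. By transversality there is a ball around $z$ on which $\big|\grad|s|\big|$ is bounded from below by some $\varepsilon>0$ outside $Z$. As long as the trajectory of a point $x$ stays in this ball, its length is at most $|s(x)|/\varepsilon$, and $|s|$ decreases exponentially along it. Hence $z$ has a neighbourhood $W_z$ whose trajectories never leave the ball and converge uniformly to points of $Z$. The set $U$ consists of the points whose trajectories enter one of the sets $W_z$, and (a) follows.

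Let $x\notin U$. The limit set of its trajectory is a nonempty connected set of critical points of $|s|^2$. It does not meet $Z$, so it is a single nondegenerate critical point. Thus $M\setminus U$ is the union of the stable manifolds of the countably many critical points in $M\setminus Z$. The codimension of such a manifold is the index of the critical point, and so (b) follows from Lemma \ref{lem:index}.

In (c), the preimage of the closed set $M\setminus U$ is a compact subset of the interior of $D^j$. After a small perturbation supported in the interior, the map is smooth near this set and transverse to all the submanifolds from (b). It then misses them, for reasons of dimension. Finally, (d) follows from (c) for $j=0$ and $j=1$.
\end{proof}

We can now prove the general form of our Lefschetz theorem.

\begin{theorem}\label{thm:lefschetz}
Let $s$ be an admissible Gaussian section of a Griffiths positive bundle of rank $r\leq n$ on $M$. Then almost surely its zero set $Z$ is a submanifold of codimension $r$, and the pair $(M,Z)$ is $(n-r)$-connected. If $r<n$, then almost surely $Z$ is connected and the inclusion $Z\subseteq M$ induces a bijection between the sets of ends.
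\end{theorem}

\begin{proof}
We may assume that $s$ is regular. By Proposition \ref{pro:flow}(c) the pair $(M,U)$ is $(n-r)$-connected. By Proposition \ref{pro:flow}(a) the same holds for $(M,Z)$.

Assume that $r<n$. Then $Z=\rho(U)$ is connected by Proposition \ref{pro:flow}(d). For a compact set $Q\subseteq M$, choose a compact set $Q'$ which contains all gradient curves meeting a compact neighbourhood of $Q$. The trajectory of a point of $U\setminus Q'$ avoids $Q$, and so does its limit. By Proposition \ref{pro:flow}(d), the retraction $\rho$ thus induces a map
$$\pi_0(M\setminus Q')=\pi_0(U\setminus Q')\longrightarrow\pi_0(Z\setminus Q).$$
Its compositions with $\pi_0(Z\setminus Q')\to\pi_0(M\setminus Q')$ and with $\pi_0(Z\setminus Q)\to\pi_0(M\setminus Q)$ are the maps induced by inclusions. Therefore the natural map $\varprojlim\pi_0(Z\setminus Q)\to\varprojlim\pi_0(M\setminus Q)$ is bijective.
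\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By Example \ref{exa:models}, the $r$ functions form an admissible section $s$ of a Griffiths positive bundle. Since $M$ has one end, (a) follows from Theorem \ref{thm:lefschetz}. Set $m:=n-r$.

\medskip

\emph{Step 1.}
Since $M$ is contractible, $Z$ is $(m-1)$-connected by Theorem \ref{thm:lefschetz}. The function $\varphi|_Z$ is a strictly plurisubharmonic exhaustion. After a small perturbation it is a Morse function whose critical points have index at most $m$, see \cite{AF59} and \cite[\S7]{Mil63}. Hence $Z$ has the homotopy type of a countable CW complex of dimension at most $m$, and $H_m(Z,\Z)$ is free. It follows that $Z$ is homotopy equivalent to a wedge of $m$-spheres. This is clear for $m=1$, and for $m\geq2$ it is a consequence of the theorems of Hurewicz and Whitehead.

\medskip

\emph{Step 2.}
To complete the proof of (b), we fix an integer $\mu\geq1$ and show that $b_m(Z)\geq\mu$ almost surely.

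Let $\overline B:=\{|z|\leq1/2\}$, and for a small $\varepsilon>0$ consider the polynomial map
$$F_0:=\big(z_1^{\mu+1}+z_2^2+\dots+z_{m+1}^2-\varepsilon,\ z_{m+2},\dots,z_n\big)\colon M\to\C^r.$$
Its zero set is cut out transversally and is transverse to $\partial\overline B$. Its intersection with $\overline B$ is the Milnor fibre of the singularity $A_\mu$, whose $m$-th Betti number is $\mu$ by \cite{Mil68}. These properties persist for all holomorphic maps $F\colon M\to\C^r$ in some neighbourhood $\mathcal O$ of $F_0$ in the compact-open topology. If $s\in\mathcal O$, then as in Step 1 the manifold $Z$ is obtained from $Z\cap\overline B$, up to homotopy, by attaching cells of dimension at most $m$. Thus $H_m(Z\cap\overline B,\Z)$ injects into $H_m(Z,\Z)$, and $b_m(Z)\geq\mu$.

We have $\Prob(s\in\mathcal O)>0$. Indeed, all $c_\alpha$ are positive, so any finite set of Taylor coefficients of $s$ is close to that of $F_0$ with positive probability. The remainder of the series is independent of these coefficients, and it tends to zero in probability as the finite set grows. Hence there is a bounded continuous function $\chi\geq0$ which vanishes outside $\mathcal O$ and satisfies $\Exp[\chi(s)]>0$.

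Choose holomorphic isometries $g_i$ of $M$ such that $\dist\big(g_i(0),g_j(0)\big)\geq|i-j|$. Lift them to the bundle and set $s_i:=g_i^*s$. Each $s_i$ has the law of $s$. As $|i-j|\to\infty$, the covariances between $s_i$ and $s_j$ tend to zero, so the Gaussian pair $(s_i,s_j)$ converges in law to a pair of independent copies of $s$. Therefore the averages $\frac1l\sum_{i=1}^l\chi(s_i)$ converge in $L^2$ to $\Exp[\chi(s)]$. It follows that almost surely $s_i\in\mathcal O$ for some $i$. The zero set of $s_i$ is $g_i^{-1}(Z)$, and so $b_m(Z)\geq\mu$.

\medskip

\emph{Step 3.}
Finally, we prove (c). Let $T$ be a tubular neighbourhood of $Z$. The normal bundle of $Z$ is trivial, so $T\setminus Z$ is homotopy equivalent to $Z\times S^1$. Choose a base point in $(T\cap U)\setminus Z$ whose forward trajectory stays in $T$. By Proposition \ref{pro:flow}(c), every loop in $M\setminus Z$ can be deformed into $U\setminus Z$. The flow then carries it into $T\setminus Z$ in finite time, without meeting $Z$. Hence $\pi_1(T\setminus Z)\to\pi_1(M\setminus Z)$ is surjective, and the class of a small circle around $Z$ is central in $\pi_1(M\setminus Z)$.

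Since $M$ is simply connected and $Z$ is connected, the conjugates of this class generate $\pi_1(M\setminus Z)$. The group is therefore cyclic. It is infinite, because $f$ has winding number one along the circle.
\end{proof}

The equality of measures in Corollary \ref{cor:main1} is a version of the flux argument from \cite{ST06,NSV07}.

\begin{proof}[Proof of Corollary \ref{cor:main1}]
We may assume that the section $s$ from Example \ref{exa:models} is regular. By Proposition \ref{pro:flow}(b) the set $M\setminus U$ has measure zero. Preimages of compact sets under $\rho$ are relatively compact by the definition of regularity.

Set $u:=\log|s|$, and define a vector field $v$ on $M\setminus Z$ by $\iota_v\omega^n=d^cu\wedge\omega^{n-1}$. It is a positive constant multiple of $\grad u$. Its flow $\psi_\tau$ exists for all $\tau\geq0$, since gradient curves are relatively compact and $|s|$ increases along the flow. As $dd^cu={-}L\omega$ outside $Z$, Cartan's formula gives
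$$\psi_\tau^*\omega^n=e^{-L\tau}\omega^n.$$

Let $\chi$ be a continuous function on $Z$ with compact support. Then $\chi\circ\rho$ is continuous on $U$, is constant along the flow, and vanishes outside a compact set $Q\subseteq M$. For $\varepsilon>0$ set $\Sigma_\varepsilon:=U\cap\{|s|=\varepsilon\}$. The flow $\psi$ gives a diffeomorphism from $\Sigma_\varepsilon\times(0,\infty)$ onto $U\cap\{|s|>\varepsilon\}$, hence
$$L\int_{U\cap\{|s|>\varepsilon\}}(\chi\circ\rho)\,\omega^n=\int_{\Sigma_\varepsilon}(\chi\circ\rho)\,d^cu\wedge\omega^{n-1}.$$
For small $\varepsilon$ the set $Q\cap\{|s|\leq\varepsilon\}$ is a compact subset of $U$. By the Poincar\'e--Lelong formula, the measures $d^cu\wedge\omega^{n-1}$ on $\{|s|=\varepsilon\}$ converge weakly to $\omega^{n-1}|_Z$. Letting $\varepsilon\to0$, we obtain $L\int_U(\chi\circ\rho)\,\omega^n=\int_Z\chi\,\omega^{n-1}$.
\end{proof}

\section{Diameter results}

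For the proof of Theorem \ref{thm:main2} we need to bound intrinsic distances by volumes. We use the classical monotonicity argument for minimal submanifolds.

\begin{lemma}\label{lem:intrinsic}
Assume that $(M,E)$ has $A$-bounded geometry. Let $Z\subseteq M$ be a closed complex submanifold of dimension $m\geq1$, with intrinsic distance $\dist_Z$. If two points $z$ and $z'$ are joined by a path in $Z\cap\overline B(x,t)$, then
$$\dist_Z(z,z')\leq C\vol\big(Z\cap B(x,t+1)\big).$$
\end{lemma}

\begin{proof}
We first show that intrinsic unit balls in $Z$ have volume at least $c$. We may work with the Euclidean metric in a chart as in Definition \ref{dfn:bounded}, with coordinate $\zeta$ centred at the given point of $Z$. For $\tau<1$ let $V(\tau)$ be the volume of the intrinsic ball of radius $\tau$. The Laplacian of $|\zeta|^2$ on $Z$ equals $4m$, and its gradient has norm at most $2\tau$ on this ball. The divergence theorem gives $2mV(\tau)\leq\tau V'(\tau)$ for almost all $\tau$. Thus $V(\tau)/\tau^{2m}$ is nondecreasing, and so it is at least the volume of the unit ball in $\C^m$.

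Now choose points on the path whose intrinsic distances from $z$ are the even integers in $[0,\dist_Z(z,z')]$. The open intrinsic unit balls around these points are disjoint and lie in $B(x,t+1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $M$ be $X$ with the metric $k\omega$, and write $Z:=Z_k$. All distances and volumes below refer to this metric, unless they carry the subscript $\omega$. Constants may now depend on $(X,\sL,\omega)$ and $p$, but not on $k$. By Example \ref{exa:projective}, $Z$ is the zero set of an $A$-admissible section $s$, with $A$ independent of $k$. We may assume that $s$ is regular. Fix a net $\Lambda\subseteq M$. It has at most $Ck^n$ points.

\medskip

\emph{Step 1.}
Set $t:=C'\log k/\log\log k$ for a large constant $C'$. By Theorem \ref{thm:curves}, with probability at least $1-k^{-p}$ we have $R(x)\leq t$ for all $x\in\Lambda$. On this event every gradient curve has diameter at most $2t$. Given a map as in (a), we deform it into $U$ by Proposition \ref{pro:flow}(c), moving points by less than $1$, and then into $Z$ by the flow. Dividing distances by $\sqrt k$, we obtain (a).

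\medskip

\emph{Step 2.}
From now on let $r=1$. By H\"older's inequality we may assume that $p>2n$. For $x\in\Lambda$ set
$$Y(x):=\vol\big(Z\cap B(x,R(x)+1)\big).$$
We claim that
\begin{equation}\label{eq:moments}
\Exp\big[Y(x)^p\big]\leq C.
\end{equation}

Applying the Poincar\'e--Lelong formula to a cut-off function, we find
$$\vol\big(Z\cap B(y,1)\big)\leq C\int_{B(y,2)}\big(1+\big|\log|s|\big|\big)\quad\text{for all }y\in M.$$
The value of $s$ at each point is a complex Gaussian with variance in $[1/A,A]$. Hence the right hand side has $L^{2p}$ norm at most $C$. By \eqref{eq:growth}, the $L^{2p}$ norm of $\vol\big(Z\cap B(x,l+1)\big)$ is then at most $Ce^{Cl}$ for each integer $l\geq1$. The Cauchy--Schwarz inequality yields
$$\Exp\big[Y(x)^p\big]\leq\sum_{l\geq1}Ce^{Cl}\,\Prob\big(R(x)>l-1\big)^{1/2},$$
and \eqref{eq:moments} follows from Theorem \ref{thm:curves}.

\medskip

\emph{Step 3.}
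For $x\in\Lambda$ the set $U\cap B(x,5)$ is connected by Proposition \ref{pro:flow}(d), and $\rho$ maps it into $Z\cap\overline B(x,R(x))$. Therefore Lemma \ref{lem:intrinsic} gives
\begin{equation}\label{eq:local}
\dist_Z\big(\rho(y),\rho(y')\big)\leq CY(x)\quad\text{for all }y,y'\in U\cap B(x,5).
\end{equation}

Fix $z_0\in Z$, and choose a point $y_x\in U\cap B(x,1)$ for each $x\in\Lambda$. Let $(\theta_x)_{x\in\Lambda}$ be a partition of unity such that $\theta_x$ is supported in $B(x,2)$ and $|\grad\theta_x|\leq C$. Set
$$F:=\sum_{x\in\Lambda}\dist_Z\big(z_0,\rho(y_x)\big)\,\theta_x.$$
By \eqref{eq:local}, all coefficients which contribute to this sum on $B(x,1)$ differ from each other by at most $CY(x)$. Hence $|\grad F|\leq CY(x)$ on $B(x,1)$. Since $\rho$ is the identity on $Z$, the inequality \eqref{eq:local} also shows that
\begin{equation}\label{eq:approx}
\big|F(z)-\dist_Z(z_0,z)\big|\leq CY(x)\quad\text{for }z\in Z\cap B(x,1).
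\end{equation}

We now return to the metric $\omega$. The gradient of $F/\sqrt k$ in this metric has norm at most $CY(x)$ on $B(x,1)$, and $\vol_\omega B(x,1)\leq Ck^{-n}$. As $p>2n$, Morrey's inequality on the fixed compact manifold $(X,\omega)$ bounds the oscillation of a function by the $L^p$ norm of its gradient. Thus
$$\big(\osc F/\sqrt k\big)^p\leq Ck^{-n}\sum_{x\in\Lambda}Y(x)^p.$$
The same bound holds for $\big(\max_{x\in\Lambda}Y(x)/\sqrt k\big)^p$, because $k^{-p/2}\leq k^{-n}$. Together with \eqref{eq:approx}, this gives
$$(\diam_\omega Z)^p\leq Ck^{-n}\sum_{x\in\Lambda}Y(x)^p.$$
Taking expectations and using \eqref{eq:moments}, we obtain (b).
\end{proof}

\end{document}
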